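\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cro}{\operatorname{cr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bb}{\mathbf b}
\newcommand{\bl}{\bm\ell}
\newcommand{\bP}{\bm\Phi}
\newcommand{\bGa}{\bm\Gamma}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title{Bulk universality for matrix models\\ of the $q$-Gaussian measure}
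\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that \'Sniady's random matrix model on qubits, and the double-scaled Sachdev--Ye--Kitaev model in the unitary symmetry class, have the level statistics of the Gaussian unitary ensemble for every $0<q<1$. Seen from a uniformly chosen bulk energy, the eigenvalues converge to the sine process. We also show that they follow the $q$-Gaussian density down to the mean level spacing, up to a power of the logarithm of the dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $0<q<1$ and $[k]_q=1+\dots+q^{k-1}$. The $q$-Hermite polynomials are given by $h_0=1$, $h_1=x$ and $h_{k+1}=xh_k-[k]_qh_{k-1}$. They are orthogonal for the $q$-Gaussian measure $\nu_q$, which is supported on $\{|x|\le2/\sqrt{1-q}\}$; see \cite{BKS}. Its density $\rho_q$ is bounded, and is smooth and positive inside the support. Write $m_q(z)=\int(x-z)^{-1}\nu_q(dx)$, and fix a compact interval $I$ of positive length in the interior of the support.

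\subsection{Matrix Models}
We consider two Gaussian $D\times D$ matrices whose spectral measures converge to $\nu_q$. Each describes about $N$ particles which interact in groups of about $\sqrt N$.

\paragraph{\'Sniady's model.} Fix $c_0>0$ and set $\varrho=c_0/\sqrt N$. For $S\subset\{1,\dots,N\}$, let $X_S$ be a GUE matrix acting on the factors of $(\C^2)^{\otimes N}$ indexed by $S$, with $\E X_S^2=1$. The $X_S$ are independent, and
\[
H=\sum_S\varrho^{|S|/2}(1-\varrho)^{(N-|S|)/2}X_S,\qquad D=2^N,\qquad q=e^{-3c_0^2/4}.
\]
This is the first example of \cite{Sniady}, with local dimension $2$. Every $q\in(0,1)$ occurs.

\paragraph{The double-scaled SYK model.} Let $N$ be odd, let $\psi_1,\dots,\psi_{2N}$ be anticommuting Hermitian unitaries on $(\C^2)^{\otimes N}$, and let $p$ be a multiple of $4$ with $e^{-p^2/N}\to q$. With independent standard Gaussian coefficients, set
\[
H=\binom{2N}{p}^{-1/2}\sum_{i_1<\dots<i_p}g_{i_1\dots i_p}\,\psi_{i_1}\cdots\psi_{i_p}.
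\]
We restrict $H$ to an eigenspace of the parity $\psi_1\cdots\psi_{2N}$, so that $D=2^{N-1}$. The congruences put this block in the unitary symmetry class.

\subsection{Local Statistics}
C\'ebron and Ho \cite{CH} proved that the Segal--Bargmann transform on \'Sniady's model converges to its $q$-deformation. Like \'Sniady's theorem, this concerns fixed polynomials in $H$. We ask how finely $\nu_q$ describes the spectrum, and what is seen at the scale $1/D$ of individual eigenvalues $\lambda_1\le\dots\le\lambda_D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(D^{-C})$ for every $C$.

\begin{theorem}[see Theorem \ref{induction}]\label{local}
For either model there is $A>0$ such that, w.o.p.,
\[
\sup_{E\in I}\ \sup_{N^A/D\le\eta\le1}\Big|\frac1D\Tr(H-E-i\eta)^{-1}-m_q(E+i\eta)\Big|=o(1).
\]
\end{theorem}

\begin{theorem}\label{main}
For either model, let $\mathcal X_E=\sum_i\delta_{D\rho_q(E)(\lambda_i-E)}$. Let $\mathcal X$ be the determinantal process with kernel $\sin\pi(x-y)/\pi(x-y)$. For every bounded, vaguely continuous function $F$,
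\[
\frac1{|I|}\int_IF(\mathcal X_E)\,dE\longrightarrow\E F(\mathcal X)\qquad\text{in probability}.
\]
Moreover, the empirical law of the gaps $D\rho_q(\lambda_i)(\lambda_{i+1}-\lambda_i)$, $\lambda_i\in I$, converges in probability to the Gaudin--Mehta law of the GUE.
\end{theorem}

We do not treat a fixed energy, the spectral edges, or the other symmetry classes.

\subsection{Earlier Work}
The global law is due to \'Sniady \cite{Sniady} for his model, to Erd\H os and Schr\"oder \cite{ES} for quantum spin glasses, and to Feng, Tian and Wei \cite{FTW} for the SYK model. Random matrix level statistics were observed numerically in the SYK model in \cite{GV,Cotler}, and are a basic expectation in many-body quantum chaos. On the rigorous side, Benigni and Cipolloni \cite{BC} recently obtained local laws for the SYK model at scales far above the level spacing, and He \cite{He} studied its eigenvectors. We know of no earlier proof of bulk universality for these models.

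There are two obstacles. Almost all the variance of $H$ is carried by $D^{o(1)}$ random variables. Also, independent copies of $H$ are not asymptotically free, so intrinsic freeness \cite{BBvH} and the matrix Dyson equation \cite{AEK} do not give even the global law.

\subsection{Method of Proof}
We show that an independent copy of $H$ becomes free once it is compressed to a narrow spectral window of $H$. The first task is to prove this with accuracy $N^{-A}$, although the $q$-Gaussian approximation has a much larger error. We pass to the Fock space and solve a Dyson equation there, by Newton's method started from the $q$-Gaussian solution. A spectral gap in the window then follows from the boundedness of the $q$-Mehler kernel, which is the kernel of the two-parameter transform of \cite{CH}. The second task is to show that these properties reproduce themselves when we add a little more noise and narrow the window. After many such steps the noise cannot be distinguished from a GUE matrix, and a theorem of Landon, Sosoe and Yau \cite{LSY} applies.

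Several ingredients come from elsewhere. Moving the spectral parameter as noise is added is the method of characteristics \cite{vSW}. Our weighted covariance is modelled on the saturated self-energy operator of \cite{AEK}. Fock space operators are used to estimate Gaussian matrices in \cite{BKNPW}. The regeneration in Lemma \ref{cluster} is that of Mallows permutations \cite{BB}, and the relations \eqref{chord} are the chord algebra of Lin and Stanford \cite{LS}.

\subsection{Organization of the Paper}
Section \ref{prelim} collects the properties of the models and sets up the Fock space. Section \ref{poly} treats windows of width $N^{-A}$. Section \ref{expo} carries out the induction on scales and proves Theorem \ref{local}. Section \ref{micro} proves Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

The letters $c,C$ denote positive constants, and $K$ denotes a power of $N$; all may change from line to line. We write $N^{-\infty}$ for a quantity smaller than every power of $N$. The normalized trace is $\tr$, the unnormalized Schatten norms are $\|\cdot\|_1$ and $\|\cdot\|_2$, and $s_2$ is the second singular value. We fix a compact bulk interval $I'$ containing $I$ in its interior. We freely use Gaussian concentration and the noncommutative Khintchine inequality $\E\|\sum g_aB_a\|\le C\sqrt N\|\sum B_a^2\|^{1/2}$ for Hermitian matrices of size at most $2^N$.

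\subsection{The $q$-Mehler Kernel}
For $|t|<1$ the series
\[
\mathsf M_t(x,y)=\sum_k t^kh_k(x)h_k(y)/[k]_q!
\]
converges with its derivatives on the support of $\nu_q\otimes\nu_q$, locally uniformly in $t$; see \cite{BKS,CH}. Set
\[
f_z(x)=\int\frac{\mathsf M_q(x,y)}{y-z}\,\nu_q(dy),\qquad\Sigma_q(E)=f_{E+i0}(E).
\]
Then $\Sigma_q$ is smooth on $I'$, and $\Im\Sigma_q(E)=\pi\rho_q(E)\mathsf M_q(E,E)\ge c$.

\subsection{Strings}
A \emph{string} is a tensor product of Pauli matrices in \'Sniady's model, and a Hermitian monomial in the $\psi_i$ in the SYK model. Its \emph{size} is the number of its nontrivial factors. Strings form an orthonormal basis for $\tr$, and $PQ=\varsigma(P,Q)QP$ with $\varsigma(P,Q)=\pm1$. Both models have the form
\begin{equation}\label{model}
H=W+\sum_ag_aA_a,\qquad A_a=\sqrt{\mu(a)}\,a,
\end{equation}
for a probability measure $\mu$ on strings. For SYK, $W=0$, and from now on $q$ stands for $e^{-p^2/N}$. In \'Sniady's model the sites are independent under $\mu$, and each nontrivial Pauli matrix has probability $\varrho/4$. We move the strings of size at most $c_0\sqrt N/2$ into $W$. Their mass is at most $e^{-c\sqrt N}$, so $\|W\|\le N^{-\infty}$ w.o.p. We condition on $W$ and renormalize $\mu$, which only rescales $H$ by $1+N^{-\infty}$.

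For a matrix $Z$ define
\[
\Phi(Z)=\sum_aA_aZA_a,\qquad\Xi(Z)=(A_bZA_a)_{a,b}.
\]
The block matrix $\Xi(Z)$ acts with an additional \emph{register} $\mathfrak h=\ell^2(\text{strings})$. We have $\Phi(Q)=\varphi(Q)Q$ with $\varphi(Q)=\sum_a\mu(a)\varsigma(a,Q)$. Define $\Phi_P$ and $\varphi_P$ in the same way, with $\mu$ conditioned on $\varsigma(a,P)=-1$. The \emph{central} strings are the identity and, for SYK, the parity.

\begin{lemma}\label{strings}
\begin{enumerate}
\item $M:=1/\max\mu\ge\exp(c\sqrt N\log N)$.
\item For a simple graph with $k$ edges and $v\le N^c$ vertices, and independent $a_u$ of law $\mu$,
$\E\prod_{\{u,u'\}\text{ edge}}\varsigma(a_u,a_{u'})=q^k(1+O(N^{-c}))$.
\item For some $c_1>0$, the set $\mathcal L=\{P:|\varphi(P)|>1-c_1\}$ has at most $M^{1/10}$ elements, and $\varphi>0$ on it.
\item Suppose that $P=P_N$ is not central and $\varphi(P)\to1$. Then $1-\varphi(P)\ge1/N$. Up to errors $N^{-\infty}$, we have $|\varphi_P(Q)|\le C|\varphi(Q)|\le C^2|\varphi(PQ)|$ for all $Q$. Also $\varphi_P(Q)-\varphi(Q)=o(1)$ for a proportion $1-o(1)$ of the strings $Q$ of each size.
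\item In \'Sniady's model, $\|\sum A_a\otimes A_a\|\le N^{-\infty}$. In the SYK model, an antiunitary commutes with all $A_a$ and exchanges the two parity eigenspaces.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is immediate. In \'Sniady's model the truncation is harmless for the others. The expectation in (2) is $(1-3\varrho^2k/4+O(v^3\varrho^3))^N$, and $\varphi(Q)=(1-\varrho)^r$ for $Q$ of size $r$. The operator in (5) is a tensor power of a matrix with eigenvalues $1-\varrho/2$ and $1-3\varrho/2$.

For SYK, the expectation in (2) is $\binom{2N}p^{-v}$ times the coefficient of $\prod x_u^p$ in $(\sum_T(-1)^{k(T)}\prod_{u\in T}x_u)^{2N}$, where $k(T)$ counts the edges inside $T$. On the torus $|x_u|=p/(2N-p)$, this polynomial equals
\[
\prod_u(1+x_u)^{2N}\exp\Big(-4N\sum_{\{u,u'\}}x_ux_{u'}+O(v^3N^{-1/2})\Big).
\]
In Cauchy's formula, each normalized factor $(1+x_u)^{2N}x_u^{-p}$ is a complex measure of mass $1$ and total variation $1+O(p^{-1/2})$. It is carried by $|\arg x_u|\le p^{-1/3}$, up to $e^{-cp^{1/3}}$. This gives (2). The same integral for $(1-x)^r(1+x)^{2N-r}$ gives $\varphi(Q)=(1+o(1))e^{-pr/N}$ for sizes $r\le\sqrt N\log^2N$. For larger $r\le N$, match the indices of $Q$ with $r$ others. Exchanging the first pair that meets $a$ exactly once reverses the sign, and such a pair exists with probability $1-N^{-\infty}$. Thus $|\varphi(Q)|\le N^{-\infty}$. The sizes $r$ and $2N-r$ give the same value. For (5), take the antiunitary commuting with all $\psi_i$; the parity has eigenvalues $\pm i$ because $N$ is odd.

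In both models (3) now follows by counting. In (4), $P$ has size $o(\sqrt N)$, up to a central factor. Condition on the part of $a$ inside the support of $P$, and apply the formulas for $\varphi$ to the remaining sites. A typical $Q$ of size $O(\sqrt N)$ avoids this support, and for larger sizes both $\varphi_P(Q)$ and $\varphi(Q)$ are small.
\end{proof}

\subsection{Fock Space}\label{fock}
The Segal--Bargmann transform identifies the Gaussian $L^2$-space with the symmetric Fock space, and $g_a$ with $\partial_a^*+\partial_a$. Thus $\sum g_aA_a=\ell+\ell^*$, where $\ell=\sum A_a\otimes\partial_a^*$. Independent Gaussian families give creation operators $b,b_1,b_2$ of other \emph{colours}. Let $\nabla=(\partial_a)_a$; it has norm $\sqrt m$ on vectors with at most $m$ particles. For creation operators $c,c'$ and deterministic $Z$,
\begin{equation}\label{exchange}
c^*Zc'=\mathbf 1_{c=c'}\Phi(Z)+\nabla_{c'}^*\,\Xi(Z)\,\nabla_c,\qquad c^*Zc\le(m+1)\Phi(Z)\quad\text{if }Z\ge0.
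\end{equation}
The inequality also holds when $Z$ acts on a register. For any function $Z$ of $g$, the matrices $\Phi(Z)$ and $\Xi(Z)$ are restrictions of $b^*Zb$ and $b_2^*Zb_1$.

\paragraph{Convention.} Norms of Fock space operators are taken on vectors with at most $m=N^{30}/y$ particles, where $y\le1$ is the smallest imaginary part of a spectral parameter in use. Up to an error $e^{-N^4}$, each operator below changes the particle number by at most $m/N^5$. For resolvents this will follow by truncating the geometric series in \eqref{resolvent} and \eqref{resolvent2}, and summing the Neumann series of the error. Products may therefore be estimated factor by factor, after doubling $m$ a bounded number of times. We leave this doubling implicit.

\begin{lemma}\label{transfer}
Let $F(g)$ be a matrix of size and norm at most $D^C$, whose multiplication operator $F$ is as above. Then $\|F(g)\|\le(1+o(1))\|F\|+e^{-N^{3/2}}$ w.o.p. Conversely, every multiplication operator satisfies $\|F\|\le e\,(\E\|F(g)\|^{2m+2})^{1/(2m+2)}$.
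\end{lemma}

\begin{proof}
Apply $(F^*F)^{N^2}$ to constant vectors, take the trace, and use Markov's inequality. The converse is H\"older's inequality and hypercontractivity.
\end{proof}

\subsection{Dyson Brownian Motion}
We use the complex Hermitian case of \cite[Theorem 2.2 and the remark following it]{LSY}.

\begin{theorem}\label{dbm}
Let $V$ be a Hermitian $d\times d$ matrix with $\|V\|\le1$, and fix $\alpha>0$. Let $d^{\alpha-1}\le y_0$ and $y_1\le d^{-\alpha}$. Suppose that $c\le\Im\tr(V-x-iy)^{-1}\le C$ for $|x|\le y_1$ and $y_0\le y\le10$. Let $X$ be a GUE matrix with $\E X^2=1$, and let $d^\alpha y_0\le t\le d^{-\alpha}y_1^2$. Then the correlation functions of $V+\sqrt tX$ near any $|x|\le y_1/2$ converge vaguely to those of $\mathcal X$. They are rescaled by the density at $x$ of the free convolution of the spectral measure of $V$ with the semicircle law of variance $t$.
\end{theorem}

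\section{Polynomial Scales}\label{poly}

In this section $H=\ell+\ell^*$ acts on the whole of $(\C^2)^{\otimes N}$, and $G(z)=(H-z)^{-1}$ with $\Im z\ge N^{-A}$ for an arbitrary fixed $A$. Errors $O(N^{-B})$, with $B$ as large as we please in terms of $A$, are \emph{negligible} and are omitted. In particular $W$ plays no role. We write $x\prec y$ for $x\le(\log N)^Cy$, where $C$ may depend on $A$ and $B$.

An operator is \emph{short} if it is a polynomial in creation and annihilation operators whose degree, and the logarithm of whose coefficients, are $\prec1$. It is \emph{balanced} if it preserves the particle number of each colour. If a balanced short operator and its inverse are bounded, then the inverse is short, by a Neumann series.

\subsection{Wick Expansion}
The operators $\ell_a=a\otimes\partial_a^*$ satisfy $\ell_a^*\ell_b=\delta_{ab}+\varsigma(a,b)\ell_b\ell_a^*$. A word is therefore a sum of normally ordered operators $\mathcal W_\pi$. Here $\pi$ pairs some annihilators with creators of the same colour on their right. Extend single creators to the left end and single annihilators to the right end, and let $\cro(\pi)$ count the crossings. The coefficients of $\mathcal W_\pi$ form a kernel $k_\pi$ between tensor powers of $L^2(\mu)$, namely the product of the signs over all crossings, averaged over the pairs. The number $\Tr(k_\pi k_\pi^*)^2$ is the expectation in Lemma \ref{strings}(2) for a graph with $4\cro(\pi)$ edges. Hence, for a balanced word of length $\prec1$ and $\pi$ with $j$ single annihilators,
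\begin{equation}\label{wick}
\|\mathcal W_\pi\|\le(2m)^j\|k_\pi\|\le2(2m)^jq^{\cro(\pi)}.
\end{equation}

\begin{lemma}\label{qrel}
For creation operators $c,c'$, we have $c^*c'=\mathbf 1_{c=c'}+qc'c^*+O(N^{-c})$.
\end{lemma}

\begin{proof}
By polarization and unitary invariance in the colours, it suffices to bound $Y=\ell^*\ell-1-q\ell\ell^*$. Its kernel is $\varsigma-q$, whose norm $r$ on $L^2(\mu)$ is $O(N^{-c})$, by Lemma \ref{strings}(2) for subgraphs of a $4$-cycle. Expand $Y^n$. At most $j^n$ partial pairings have $j$ single annihilators. The kernel of each is a product of unitaries and of $n$ copies of $\varsigma-q$, so it has norm at most $r^n$. Its norm is also at most $2^{n+1}q^{j(j-1)/2}$. Indeed, we may expand the factors $\varsigma-q$, and the $i$-th single annihilator from the right crosses $i-1$ chords. The geometric mean of the two bounds gives $\|Y\|^n\le(2n\sqrt r)^ne^{C\log^2m}$. Take $n=\lceil\log^2N\rceil$.
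\end{proof}

In particular $\|\ell\|^2\le(1-q)^{-1}+O(N^{-c})$. With $\kappa=1-(1-q)\ell\ell^*$, and up to $O(N^{-c})$, the spectrum of $\kappa$ lies in $[0,1]$ and
\begin{equation}\label{kappa}
\kappa\ell=q\ell\kappa,\qquad(1-q)^n\ell^{*n}\ell^n=\prod_{i=1}^n(1-q^i\kappa)\quad(n\prec1).
\end{equation}
The errors in the next lemma are much smaller.

\begin{lemma}\label{cluster}
Let $R$ be short. If $R$ is balanced, there are $n\prec1$ and a scalar $c(R)$ such that $(1-q)^k\ell^{*k}(R-c(R))\ell^k$ is negligible for $k=n,n+1$. If $R$ does not involve the colour of $b$, then $(1-q)^{n/2}b^*R\ell^n$ is negligible for some $n\prec1$. In both cases we may take $n\ge\log^2N$.
\end{lemma}

\begin{proof}
Let $R$ be a balanced word of length $r$, and put $C_r=e^{C(r+\log m)\log m}$. Call $k$ a \emph{cut} of a partial pairing of $\ell^{*n}R\ell^n$ if the subword $\ell^{*k}R\ell^k$ is completely paired within itself.

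Build $\pi$ by treating the annihilators from right to left. If $a$ creators are available, taking the $i$-th nearest costs $q^{i-1}$, and staying single costs $2mq^a$. These costs multiply to the weight in \eqref{wick}, and ignoring colours only increases their sum. For the $k$-th outer annihilator $a\ge n-k+1$. So singles increase the total by a factor at most $C_r$, and a single in $\ell^{*\lfloor n/2\rfloor}R$ costs a further $e^{-cn}$. After multiplication by $1-q$, the other choices are independent geometric variables $i$. The number $Y$ of unused creators to the left of the last used one evolves by $Y\mapsto\max(Y,i)-1$, and cuts are the zeros of $Y$. This chain has a geometric drift towards $0$, so its hitting times have exponential tails. Hence the terms with no cut have total norm at most $C_re^{-cn}(1-q)^{-n}$. Likewise, the total weight $\alpha_k$ of the pairings of $\ell^{*k}R\ell^k$ with first cut $k$ is $O(C_re^{-ck}(1-q)^{-k})$.

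Kernels factorize exactly at cuts. Splitting at the first and last cut gives
\[
\ell^{*n}R\ell^n=\sum_{k+l+j=n}\alpha_ku_lZ_j+(\text{terms with no cut}),
\]
where $u_l$ is the vacuum value of $\ell^{*l}\ell^l$, and $Z_j$ is the part of $\ell^{*j}\ell^j$ with no positive cut. For the same reason $u_l=\sum_k\beta_ku_{l-k}$. By Lemma \ref{strings}(2), $(1-q)^k\beta_k$ is $1+o(1)$ times the probability that $Y$ first returns to $0$ at time $k$. This law is aperiodic with exponential tails. Rouch\'e's theorem for $1-\sum_{k\le n+1}\beta_kx^k$ gives $u_l=x_0^{-l}(u_\infty+O(e^{-cl}))$, with $x_0=1-q+o(1)$. Compare the expansion with the one for $R=1$. With $c(R)=\sum_{k\le n}\alpha_kx_0^k$, the error is $C_re^{-cn}(1-q)^{-n}$, both for $n$ and for $n+1$. Summing over words proves the first claim. For the second, the word $R^*bb^*R$ allows no cut.
\end{proof}

\subsection{Factorization of the Resolvent}
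For $z\in I'+i[0,1]$, consider the equation
\[
\gamma(x)^{-1}=-z-\frac{1-qx}{1-q}\,\gamma(qx).
\]
At $x=0$ take the root with positive imaginary part. Then $\zeta=\gamma(0)^2/(1-q)$ satisfies $|\zeta|\le1$ and $|1-\zeta|\ge c$. By the Schwarz lemma, the equation is a contraction on analytic functions on a small disc which have this value at $0$ and stay close to it. The equation itself then extends $\gamma$ to a neighbourhood of $[0,1]$. The solution is continuous in $z$, and $\Im\gamma\ge c$ on $[0,1]$. Iterating it gives the continued fraction of $m_q$, so $\gamma(1)=m_q(z)$.

Let $\Gamma=\gamma(\kappa)+O(N^{-c})$ be short and balanced, and put $T_+=-\Gamma\ell$, $T_-=-\Gamma^*\ell$. By \eqref{kappa}, for $n\prec1$,
\[
T_+^n=(-\gamma(0))^n\ell^n\prod_{i=1}^n\frac{\gamma(q^i\kappa)}{\gamma(0)}+O(N^{-c}),
\]
and similarly for $T_-$. The product is bounded. For short balanced $R$ and signs $\alpha,\beta$, Lemma \ref{cluster} and \eqref{kappa} give $|c(R)|\le C\|R\|$ and
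\begin{align}
T_\alpha^{*n}(R-c(R))T_\beta^n&=O(N^{-c}\|R\|),\label{mix1}\\
T_-^{*(n+1)}RT_+^{n+1}-\zeta\,T_-^{*n}RT_+^n&=O(N^{-c}\|R\|).\label{mix2}
\end{align}
In the same way, $O=b^*R$ satisfies $\|OT_\pm^n\|\le N^{-c}\|O\|$ when $R$ is short and free of the colour of $b$. Since $OT_\pm^n$ has the same form as $O$, we may iterate a bounded number of times. Together with Lemma \ref{qrel}, this gives
\begin{equation}\label{isolate}
b^*RT_\pm^n\text{ is negligible for some }n\prec1,\qquad\|b^*T_\pm^k\|\le Cq^k+N^{-c}\quad(k\prec1).
\end{equation}

Complex conjugation changes each $A_a$ by a sign. Composing it with the same signs on the $g_a$ gives a conjugation $\mathcal J$ which commutes with $\ell$.

\begin{lemma}\label{dyson}
There is a short balanced $S$ such that $\Gamma=-(z+S)^{-1}$ satisfies $\Gamma=\gamma(\kappa)+O(N^{-c})$, $S=\ell^*\Gamma\ell$ and $\mathcal JS\mathcal J=S^*$.
\end{lemma}

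\begin{proof}
Start from a polynomial approximation of $S=-z-\gamma(\kappa)^{-1}$. By \eqref{kappa}, the residual $R=\ell^*\Gamma\ell-S$ is $O(N^{-c})$. Replacing $S$ by $S+Z$ changes it by $\cM Z-Z+O(\|Z\|^2)$, where $\cM Z=T_-^*ZT_+$. Take
\[
Z=\sum_{k<n}\cM^kR+(1-\zeta)^{-1}\cM^nR.
\]
Then $Z$ is short, has the required symmetry, and $\|Z\|\prec\|R\|$. By \eqref{mix2}, $Z-\cM Z=R+O(N^{-c}\|R\|)$. A bounded number of these steps makes the residual negligible.
\end{proof}

Put $B=\Im(z+S)\ge c$. Since $\Im\Gamma=\Gamma^*B\Gamma=\Gamma B\Gamma^*$, we obtain
\begin{equation}\label{resolvent}
H-z=(1-T_-^*)\Gamma^{-1}(1-T_+),\qquad T_\pm^*BT_\pm=B-\Im z,\qquad G(z)=\sum_{j,k\ge0}T_+^j\Gamma T_-^{*k}.
\end{equation}

\begin{lemma}\label{inout}
Let $z=E\in I'$. Every vector can be written $\psi=\psi_++\psi_-$, with $\|\psi_\pm\|\le C\|\psi\|$ and
\[
\|(1-T_\pm^n)\psi_\pm\|^2\le Cn\|\psi\|\,\|(H-E)\psi\|\qquad(n\prec1).
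\]
If $OT_\pm^n$ is negligible for some $n\prec1$, then $\|O\psi\|^2\prec\|O\|^2\|\psi\|\,\|(H-E)\psi\|$.
\end{lemma}

\begin{proof}
Set $\psi_+=(2iB)^{-1}(\ell-E-S^*)\psi$ and $\psi_-=-(2iB)^{-1}(\ell-E-S)\psi$. By \eqref{resolvent} and its adjoint, $(1-T_\pm^*)B\psi_\pm=\pm(H-E)\psi/2i$. Since $T_\pm$ is an isometry for the form $B$,
\[
\|B^{1/2}(1-T_\pm^n)\psi_\pm\|^2=2\Re\langle(1-T_\pm^{*n})B\psi_\pm,\psi_\pm\rangle.
\]
Telescoping gives the first claim. For the second, write $O\psi_\pm=O(1-T_\pm^n)\psi_\pm$.
\end{proof}

For $E\in I'$ and $\eta\ge N^{-A}$, let $w=(1+(H-E)^2/\eta^2)^{-1/4}$.

\begin{proposition}\label{firstfree}
For $\Re z\in I'$ and $\Im z\ge N^{-A}$, w.o.p.
\[
\Phi(G(z))=f_z(H)+o(1),\qquad\|\Phi(G(z))\|+\|\Xi(G(z))\|\le C,\qquad\tr G(z)=m_q(z)+o(1).
\]
The last estimate also holds in each parity eigenspace. Moreover, there is a scalar $c(z,E)$ such that
\[
\|w(\Phi(G(z))-c(z,E))w\|+\|w\,\Xi(G(z))\,w\|\prec\eta^{1/4}.
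\]
\end{proposition}

\begin{proof}
By \eqref{isolate}, the series \eqref{resolvent} can be truncated inside $b^*Gb$ and $b_2^*Gb_1$. These operators are therefore short and bounded. Up to $o(1)$, they are also equicontinuous in $z$ as $\Im z\downarrow0$. For fixed $\Im z>0$ we may approximate $G$ by a polynomial in $H$, and Lemma \ref{qrel} gives $\Phi(h_k(H))=q^kh_k(H)+o(1)$. This identifies $\Phi(G)$. The vacuum value of $G$ is that of $\Gamma$, namely $\gamma(1)+o(1)$. By Bessel's inequality, normalized traces of products of boundedly many strings and resolvents have Lipschitz constant at most $KM^{-1/2}$ in $g$. The first three claims now follow from Lemma \ref{transfer} and concentration.

Let $\|\psi\|\le1$ and $\|(H-E)\psi\|\le\sqrt\eta$. We compute up to errors $\prec\eta^{1/4}$, with $T_\pm$ taken at $E$. Lemma \ref{inout} and \eqref{isolate} give $b_2^*Gb_1\psi=0$. Next let $R$ be short and bounded. The form $\langle\psi_\alpha,R\psi_\beta\rangle$ does not change when $R$ is multiplied by $T_\alpha^*$ on the left or by $T_\beta$ on the right. So we may make each homogeneous component of $R$ balanced. If $\alpha\ne\beta$, the form vanishes, because the proof of Lemma \ref{dyson} solves $Z-\cM Z=R$. If $\alpha=\beta$, iterating \eqref{mix1} shows that it equals $c_\alpha\|\psi_\alpha\|^2$. The constant $c_\alpha$ is the same for all approximately $T_\alpha$-invariant vectors. If $R=R^*=\mathcal JR\mathcal J$, we may take $c_+=c_-$, since $\mathcal J$ exchanges $T_+$ and $T_-$. Applying this also to $R=1$ gives $\langle\psi,R\psi\rangle=c_+\|\psi\|^2$.

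Use this for $R=\Phi(\Re G)$ and $R=\Phi(\Im G)$, with $\psi=\sqrt\eta\,G(E+i\sqrt\eta)\xi$, and apply Lemma \ref{transfer}. This proves the last estimate on the spectral subspace $|H-E|\le\sqrt\eta$. On its complement $w\le\eta^{1/4}$.
\end{proof}

\subsection{A Spectral Gap}

\begin{proposition}\label{firstgap}
Let $N^{-A}\le\eta\le N^{-2}$. On $\C^D\otimes\C^D$, w.o.p.,
\[
s_2\Big(\sum_awA_aw\otimes\overline{wA_aw}\Big)+\Big\|\sum_awA_aw\otimes wA_aw\Big\|=o(\eta).
\]
\end{proposition}

\begin{proof}
We work with matrix-valued functions of $g$, with norm $(\E\tr X^*X)^{1/2}$. Let $H_i=\ell_i+\ell_i^*$, $i=1,2$, be left and right multiplication by $H$. Then $\Phi=\sum A_a\otimes\bar A_a$ creates a particle of a new colour on one side and annihilates it on the other. So \eqref{isolate} holds on either side with $\Phi$ in place of $b^*$, and
\begin{equation}\label{chord}
[\ell_1,\ell_2]=0,\qquad[\ell_1^*,\ell_2]=\Phi,\qquad\Phi\ell_i=q\ell_i\Phi+O(N^{-c}).
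\end{equation}

\emph{Step 1: local bounds.} Suppose that $\|\psi\|\le K$ and $\|\psi\|\|(H_i-E)\psi\|\le C$ for one $i$. Let $\Pi_k=\mathbf 1_{|\Phi|>q^k}$. Write $\Pi_k\psi_\pm=\sum_l\Pi_kT_\pm^{lk}(1-T_\pm^k)\psi_\pm$, and use $\|\Pi_kT_\pm^j\|\le q^{-k}\|\Phi T_\pm^j\|$. Lemma \ref{inout} gives $\|\Pi_k\psi\|\prec1$ for $k\le C\log N$, and
\begin{equation}\label{shell}
\|\Pi_k\psi\|^2\le Ck\quad(1\le k\le c\log N),\qquad\text{hence}\qquad\||\Phi|^{1/8}\psi\|\le C.
\end{equation}

\emph{Step 2: a uniqueness statement.} Call a sequence $\psi=\psi_N$ \emph{admissible} if $\|\psi\|\le C\eta^{-1/2}$ and $\|(H_i-E)\psi\|\le C\eta^{1/2}$ for both $i$. We claim:
\begin{equation}\label{rellich}
\text{if }\mathbf 1_{|\Phi|>t_0}\psi\to0\text{ for some }t_0<1,\text{ then }|\Phi|^{1/2}\psi\to0.
\end{equation}
Pass to a Hilbert space ultraproduct, where Lemma \ref{qrel} and \eqref{chord} hold exactly. By \eqref{shell}, $\psi$ defines a linear form on the range of $|\Phi|^{1/4}$, and so it has well-defined components on spectral subspaces of $\Phi$ away from $0$. This form vanishes on the range of $(H_i-E)\Phi$. Indeed, $\Phi H_i-(q^{-1}\ell_i^*+q\ell_i)\Phi$ has norm $O(N^{-c})$, and it sends $\psi$ to $o(1)$ by the last part of Lemma \ref{inout}.

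Suppose that the form is nonzero. Let $t\le t_0$ be the top of its spectral support for $|\Phi|$, and let $\psi_0\ne0$ be its component on $|\Phi|>\sqrt q\,t$. Testing the equations on the subspace $|\Phi|>t/\sqrt q$ gives $\ell_1^*\psi_0=\ell_2^*\psi_0=0$. Hence $h_k(H_i)\psi_0=\ell_i^k\psi_0$, and \eqref{chord} gives
\[
\langle h_j(H_1)\psi_0,h_k(H_2)\psi_0\rangle=\delta_{jk}[k]_q!\,\langle\psi_0,\Phi^k\psi_0\rangle.
\]
The joint spectral measure of $(H_1,H_2)$ at $\psi_0$ is thus a mixture of the measures $\mathsf M_{t'}\,\nu_q\otimes\nu_q$ with $|t'|\le t_0$. It has a bounded density. A product of two Fej\'er-type polynomials gives $F$ of degree at most $2k$, with $F(E,E)=1$ and $\|F(H_1,H_2)\psi_0\|\le C/k$. By \eqref{shell},
\[
\|\psi_0\|^2=\langle F(H_1,H_2)\psi_0,\psi\rangle\le Ck^{-1}\sqrt k\longrightarrow0.
\]
This contradiction proves \eqref{rellich}.

\emph{Step 3: the strings in $\mathcal L$.} Let $z=E+i\eta$, $G=G(z)$ and $J=\Im G$. Conjugation by a string preserves the law of $H$. So $\tr(P'JPJ)$ has mean zero for $P'\ne P$, and in all cases it is within $KM^{-1/2}$ of its mean w.o.p. We show that
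\begin{equation}\label{slow}
\eta\,\E\tr(PJPJ)\to0\qquad\text{for every sequence of noncentral }P\in\mathcal L.
\end{equation}
If $\varphi(P)$ stays away from $1$, apply \eqref{rellich} to the admissible vector $\eta JPJ$, whose components on $\mathcal L\setminus\{P\}$ tend to zero in norm.

Suppose that $\varphi(P)\to1$. Let $z'\in\{z,\bar z\}$, $G'=G(z')$ and $X=GPG'$. Let $\Sigma=\Sigma_q(E)$, and let $\Sigma'$ be $\Sigma$ or $\bar\Sigma$ according to $z'$. The vector $\eta X$ is admissible. It suffices to show that $\vartheta=\lim\eta\,\E\tr(PX)$ vanishes in both cases.

By \eqref{resolvent} and \eqref{isolate}, the vector $|\Phi|^{1/2}G$ is bounded. The mean square coefficient of $G$ on a string depends only on its size. Lemma \ref{strings}(4) therefore shows that $P\Phi_P(G)$ is the image of a bounded vector under $|\Phi|^{1/2}$, and that it has the same limit $Pf_z(H)$ as $P\Phi(G)$. In the limit, $Ph_k(H)$ is an eigenvector of $\Phi$ with eigenvalue $q^k$. Expanding $f_z$ in the $h_k$ and using the equations of Step 2, we get
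\[
\eta\,\E\tr(P\Phi_P(G)X)\to\Sigma\vartheta,\qquad\eta\,\E\tr(\Phi_P(G')PX)\to\Sigma'\vartheta.
\]
The same holds with $\Phi$ in place of $\Phi_P$. Gaussian integration by parts in $\tr(P(H-z)X)=\tr G'$ and $\tr(PX(H-z'))=\tr G$ gives
\begin{align*}
\E\tr\big[(zP+P\Phi(G)+\Phi(G'P))X\big]&=O(1),\\
\E\tr\big[(z'P+\Phi(PG)+\Phi(G')P)X\big]&=O(1).
\end{align*}
Now $\Phi(PG)=P\Phi(G)-(1-\varphi(P))P\Phi_P(G)$, and similarly for $\Phi(G'P)$. If $z'=z$, the first identity yields $(E+2\Sigma)\vartheta=0$. If $z'=\bar z$, subtract the identities and multiply by $\eta/(1-\varphi(P))\le1/N$; this yields $(\Sigma-\bar\Sigma)\vartheta=0$. Since $\Im\Sigma>0$, \eqref{slow} follows.

\emph{Step 4: conclusion.} Let $\mathcal Q$ be the map $X\mapsto\eta^{3/2}GXG^*$. It sends unit vectors to admissible ones. By \eqref{rellich}, for every $\alpha>0$ there is $C_\alpha$ such that, for large $N$,
\[
\mathcal Q^*(|\Phi|-C_\alpha\Pi_{\mathcal L})\mathcal Q\le\alpha,
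\]
where $\Pi_{\mathcal L}$ projects onto the span of $\mathcal L$. The left side is bounded by \eqref{shell}. Adding a constant and using Lemma \ref{transfer}, we obtain the inequality for fixed $g$ w.o.p., with $2\alpha$. By Step 3 and Lemma \ref{strings}(3), the noncentral strings contribute $o(1)$ to $\mathcal Q^*\Pi_{\mathcal L}\mathcal Q$. Thus $|\Phi|^{1/2}\mathcal Q$ is within $o(1)$ of rank one on $\C^D\otimes\overline{\C^D}$. For SYK it is $o(1)$ on the blocks between opposite parities.

The same statements hold for $\eta^{-1/2}|\Phi|^{1/2}(w\otimes\bar w)$. Indeed, $w^2\le C\eta\sum_y\Im G(E+iy)$, where $y/\eta$ runs over powers of $2$. By \eqref{shell},
\[
\big\||\Phi|^{1/2}\big(\Im G(E+iy)\otimes\overline{\Im G(E+iy')}\big)|\Phi|^{1/2}\big\|\le C/\max(y,y').
\]
So the part where $|H_i-E|>R\eta$ for some $i$ has squared norm $O(R^{-1}\log R)$. On the remaining part, $\eta^{-1/2}w\otimes\bar w$ is $\mathcal Q$ times an operator of norm $O(R)$. Lemma \ref{strings}(5) finishes the proof.
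\end{proof}

\section{Exponential Scales}\label{expo}

\subsection{Windows}
From now on all matrices act on $\C^D$. Let $H$ be a deterministic Hermitian matrix with $\|H\|\le N^2$, and let $E\in I'$, $\eta>0$. The \emph{window} $(H,E,\eta)$ is described in its own units. We put $L=D\eta$, replace $H$ by $(H-E)/\eta$, and set
\[
w=(1+H^2)^{-1/4},\qquad\langle Z\rangle=\Tr(w^4Z)/\Tr w^4.
\]
We replace $A_a$ by $\eta^{-1/2}(A_a-\langle A_a\rangle)$, and form $G(\omega)$, $\Phi$, $\Xi$ with the new matrices. Put
\[
\Sigma(\omega)=\langle\Phi(G(\omega))\rangle,\quad\bA_a=wA_aw,\quad\bP(Z)=\sum\bA_aZ\bA_a,\quad\bC=\sum\bA_a\otimes\bA_a.
\]
The singular values of $\bP$ refer to the Hilbert--Schmidt norm. Let $\bF$ be $w^2\otimes w^2$ times the tensor flip; it is the analogue of $\bC$ for GUE noise. Fix a large constant $R$ and the box $\Omega=\{|\Re\omega|\le R,\ 1/R\le\Im\omega\le R\}$.

\begin{definition}
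The window is \emph{regular} if $\Sigma(\omega)=\Sigma_q(E)+o(1)$ and $L^{-1}\Tr G(\omega)=m_q(E+i0)+o(1)$ on $\Omega$. It has \emph{parameters} $\delta,\eps$ if
\[
\sup_\Omega\Big(\|w(\Phi(G(\omega))-\Sigma(\omega))w\|+\|w\,\Xi(G(\omega))\,w\|\Big)\le\delta,\qquad s_2(\bP)+\|\bC\|\le\eps.
\]
Its \emph{defect} $\mathfrak d$ is the Hilbert--Schmidt distance from $\bC$ to the span $\mathcal V$ of $\bF$ and of all tensors $w^2\otimes Z$, $Z\otimes w^2$. Finally, $\sigma^2=L^{-1}\|(\Tr\bA_a\bA_b)_{a,b}\|$.
\end{definition}

We consider regular windows with $\delta\ge1/D$, with $\eps$ below a small constant $\eps_0$, and with
\begin{equation}\label{far}
\Phi(w^2)\le K+K\delta w^{-2},\qquad\Tr w^2+\Tr(w^2\Phi(w^2))\le KL.
\end{equation}
These two bounds will come from the larger windows. They imply $\|\bP(1)\|\le K$ and $\|\bP(Z)\|_1\le KL\|Z\|$. Let $u=w^2/\|w^2\|_2$ and $\lambda=\Im\Sigma(i)$. Then $\bP(w^2)-\lambda w^2$ has norm at most $\delta$ and trace norm at most $KL$. Therefore
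\begin{equation}\label{rankone}
\bP=\lambda|u\rangle\langle u|+O(\eps+K\sqrt\delta).
\end{equation}
The $\bA_a$ are orthogonal to $u$. If $p_0$ is the projection onto $u^\perp$, it follows that
\begin{equation}\label{gue}
\|\bC-v(p_0\otimes p_0)\bF\|_2=\mathfrak d
\end{equation}
for a real $v$. Computing $\langle u,\bP u\rangle$ gives $v(\Tr w^4+O(1))=\lambda+O(\mathfrak d)$. Reading $\bC$ as $\sum|\bA_a\rangle\langle\bA_a|$, we get
\begin{equation}\label{sigma}
\sigma^2\le C(\mathfrak d+1)/L.
\end{equation}

\begin{lemma}\label{compare}
Let $\chi=\mathbf 1_{|H|\le R_0}$ with $2\le R_0\le K$. Let $V$ be Hermitian, with $\|wVw\|\le K$ and $\|(1-\chi)wVw(1-\chi)\|\le1/10$. If $|\Re z|\le R_0/2$, then $\|w^{-1}(H+V-z)^{-1}w^{-1}\|\le K(1+1/\Im z)$.
\end{lemma}

\begin{proof}
Let $(H+V-z)\psi=w\xi$. The imaginary part gives $\Im z\,\|\psi\|^2\le\|w^{-1}\psi\|\|\xi\|$. Solving for $(1-\chi)\psi$ gives $\|w^{-1}\psi\|\le K\|\psi\|+K\|\xi\|$. Combine the two inequalities.
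\end{proof}

\subsection{One Step}\label{step}
Let $\theta\le N^{-C_0}$ and $\delta\le\theta^{C_0}$, with $C_0$ large. Let $1-\theta\le s\le1$, and add fresh noise:
\[
H'=H+\sqrt s\sum_ag_aA_a+s\Re\Sigma_q(E).
\]
The \emph{new window} is that of $H'$ at energy $0$ and scale $\theta$. Its data carry a prime. We write $X\approx Y$ when $\|X-Y\|\le\delta^c$; such errors absorb factors $\theta^{-C}$.

For $z$ near $0$ or in $i[0,1]$, regularity gives a unique analytic solution $\omega=\omega(z)$, well inside $\Omega$, of $\omega=z+s(\Sigma(\omega)-\Re\Sigma_q(E))$. Put $y=\Im z$ and
\[
U=w^{-1}G(\omega)w^{-1},\qquad\bG(z)=w^{-1}(H'-z)^{-1}w^{-1}.
\]
Both $U$ and $U^{-1}$ are bounded. Let $\bl,\bb$ be the creation operators formed with the $\bA_a$. Set $U_+=U$, $U_-=U^*$ and $\bT_\pm=-\sqrt s\,U_\pm\bl$. By \eqref{exchange} and Cauchy's estimate,
\begin{equation}\label{ward}
\bT_\alpha^*w^2\bT_\beta=c_{\alpha\beta}w^2+O(m\delta),\qquad c_{++}=c_{--}=1-\frac y{\Im\omega},\qquad c_{-+}=\overline{c_{+-}}=s\frac{d\Sigma}{d\omega}=o(1).
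\end{equation}

\begin{lemma}\label{basic}
Let $y\ge\theta/R$, and put $\|\xi\|_\Lambda^2=\|w\xi\|^2+\|\xi\|^2/\Lambda$ for $\theta^{-3}\le\Lambda\le\delta^{-1/2}$.
\begin{enumerate}
\item $\|\sum v_a\bA_a\|\le K\delta^{1/4}$ for every unit vector $(v_a)$. Hence $\bT_\pm^*(\xi\otimes\cdot)\approx0$ for every deterministic unit vector $\xi$.
\item $\|\bl\|\le K$ and $\|\bG(z)\|\le K(1+1/y)$. The latter holds also for $z=iy$ with $y>1$.
\item $\|\bT_\pm\xi\|_\Lambda\le(1-cy)\|\xi\|_\Lambda$ and $\|\bT_\pm^k\|\le Ke^{-cky}$. For $k\ge N$, $\|\bT_\pm^k\xi\|\le K\|\xi\|_\Lambda$.
\item We have $L^{-1}\Tr(H'-z)^{-1}\approx L^{-1}\Tr G(\omega)$ w.o.p., and
\begin{equation}\label{resolvent2}
\bG(z)=\sum_{j,k\ge0}\bT_+^jU\bT_-^{*k}+O(Ky^{-C}m\delta).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=\mathbf 1_{|H|\le R_0}$ and $\bA(v)=\sum v_a\bA_a$. The bound on $\Xi(\Im G(i))$ gives $\|\chi\bA(v)\|^2\le CR_0\delta$. By \eqref{far}, $\|(1-\chi)\bP(1)(1-\chi)\|\le K/R_0+K\delta$. Taking $R_0=\delta^{-1/2}$ proves (1).

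Now let $R_0$ be a large power of $N$, and $\mathbf X=\sum g_a\bA_a$. By the Khintchine inequality, concentration and (1), we have $\|\mathbf X\|\le K$ and $\|(1-\chi)\mathbf X(1-\chi)\|\le1/N$ outside an event of probability $\exp(-\delta^{-1/3})$. By Lemmas \ref{compare} and \ref{transfer}, this gives (2) and $\|(1-\chi)\bl(1-\chi)\|\le C/N$. Also $\|\chi\bl\xi\|\le K\|w\bl\xi\|\le K\|w\xi\|+K\sqrt{m\delta}\,\|\xi\|$. Thus
\[
\|\bT_\pm\xi\|\le K\|w\xi\|+\tfrac12\|\xi\|,\qquad\|w\bT_\pm\xi\|^2\le(1-y/\Im\omega)\|w\xi\|^2+Cm\delta\|\xi\|^2,
\]
which imply (3). Finally, \eqref{exchange} gives
\[
\bG^{-1}=U^{-1}+\sqrt s(\bl+\bl^*)+s\Sigma(\omega)w^2=(1-\bT_-^*)U^{-1}(1-\bT_+)+O(m\delta).
\]
This proves \eqref{resolvent2}. By (1), the diagonal entries of $\bG$ and $U$ in an eigenbasis of $H$ agree up to $\delta^c$. Sum them against $w^2$ and use \eqref{far}.
\end{proof}

Set $n=4N^2$. The same inequalities give $\|\bT_\pm^k\|\le K$ for $k\le n$ on a full disc $|z|\le1/K$. They also hold if the factors have different colours.

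The new weight is $w'=wZ$, with $w'^2=\theta|H'-i\theta|^{-1}$. Dominating $|H'-i\theta|^{-1}$ by a dyadic sum of imaginary parts of resolvents, we get w.o.p.
\begin{equation}\label{Z}
ZZ^*\le K\theta+C\theta\sum_{\theta\le y\le1}\Im\bG(iy).
\end{equation}
Cutting at $|H'|=\theta^{2/3}$ gives in the same way
\begin{equation}\label{split}
Z=Z_0V+Z_1,\qquad Z_0=\theta\,\bG(i\theta)^*w,\qquad\|V\|\le2\theta^{-1/6},\qquad\|Z_1\|\le K\theta^{1/6}.
\end{equation}
Here $Z_0Z_0^*=\theta\Im\bG(i\theta)$, and $\|Z\|,\|Z_0\|\le K$. By Lemma \ref{basic}, $\Tr w'^4\asymp\theta L$ and $\Tr w'^2\le K\theta L$. The new centring vector $(\langle A_a\rangle')_a$ therefore has length at most $K\sigma/\sqrt\theta$. It changes the new parameters by at most $\theta^{-C}\sigma$ and does not change the defect, so we may ignore it in the proofs.

Except in Proposition \ref{propeps}, we work in the \emph{standard regime}
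\begin{equation}\label{regime}
\sigma\le x^{1/5},\qquad\eps=x^{\mathsf a},\qquad\delta=x^{\mathsf b},\qquad x^{2\mathsf g}\le\theta\le x^{\mathsf g/2},\qquad x\le N^{-A}.
\end{equation}
The constants $1\gg\mathsf a\gg\mathsf b\gg\mathsf g\gg1/A$ are chosen in this order.

\subsection{Long Products}
A \emph{long product} $S$ has between $N^2$ and $\theta^{-C}$ factors. Each factor is a creation operator formed with the $\bA_a$, multiplied by deterministic matrices of norm at most $\theta^{-C}$. All but boundedly many factors are contractions for $\|\cdot\|_{\theta^{-3}}$.

\begin{lemma}\label{long}
For a long product $S$, weighted creation operators $c,c'$ and deterministic $Y$,
\[
\|(c^*Yc'-\mathbf 1_{c=c'}\bP(Y))S\|\le\delta^{10}\|Y\|,\qquad\|\bb^*S\|\le\delta\eps.
\]
\end{lemma}

\begin{proof}
After a similarity of condition number $\theta^{-C}$, the contractions are contractions for the usual norm. Fix a large integer $j$. Let $O\ge0$ be deterministic on $\C^D\otimes\mathfrak h$, and let $V$ be a block of $j$ factors. Apply the inequality in \eqref{exchange} $j$ times, and expand the resulting copies of $\bP$ by \eqref{rankone}, stopping at the first rank-one term. Since $\|u\|\le CL^{-1/2}$ and $\|\bP(1)\|\le K$, this gives $V^*OV\le O'$ with $O'$ deterministic and
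\begin{equation}\label{block}
\|O'\|_2\le\theta^{-C_j}\big(\delta^{j/3}\|O\|_2+L^{-1/2}\|\Tr_{\C^D}O\|_2\big).
\end{equation}
Suppose that $O=\Pi$ is a projection with $\|\Pi\|_2\le\alpha\sqrt L$. Then $\|O'\|_2\le t\|\Pi\|_2/2$, where $t=2\theta^{-C_j}(\delta^{j/3}+\alpha)$. The projection $\Pi'=\mathbf 1_{O'>t}$ satisfies
\[
\|\Pi V(1-\Pi')\|\le\sqrt t,\qquad\operatorname{rank}\Pi'\le\tfrac14\operatorname{rank}\Pi.
\]
After $O(N)$ blocks the projection is zero. Cutting a general $O$ at height $\sqrt\alpha$, we conclude that
\begin{equation}\label{entropy}
\|O\|\le\theta^{-C_j},\quad\|O\|_2\le\alpha\sqrt L\quad\Longrightarrow\quad\|O^{1/2}S\|\le\theta^{-C_j}(\alpha+\delta^j)^c,
\end{equation}
with $c$ independent of $j$. This remains true if one factor of $S$ creates its particle in the register. That factor multiplies Hilbert--Schmidt norms by at most $\theta^{-C}$, and we cut again after it.

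For $O=\bb\bb^*$ we have $\|O\|_2^2\le KL$ and $\|\Tr_{\C^D}O\|_2\le K\sigma L$. One use of \eqref{block}, followed by \eqref{entropy}, gives $\|\bb^*S\|\le\theta^{-C_j}(\sigma+\delta^j)^c\le\delta\eps$.

For the first claim, let $\|Y\|\le1$ and let $O$ be the squared modulus of $(\bA_bY\bA_a)_{a,b}$. Its blocks are $\bP(Y^*\bA_{a}\bA_{b}Y)$. If $u_1$ is the top singular vector of $\bP$, then
\[
\|O\|_2^2\le2\eps^2\sum_{a,b}\|\bA_a\bA_b\|_2^2+C\sum_{a,b}|\Tr(Yu_1^*Y^*\bA_a\bA_b)|^2\le K(\eps^2+\sigma^2)L.
\]
Now use \eqref{exchange}. The operator $\nabla S$ is $S\nabla$ plus a sum of long products in which one factor creates its particle in the register. So \eqref{entropy} applies to every term.
\end{proof}

Define $\cM_{\alpha\beta}(Y)=s\bP(U_\alpha^*YU_\beta)$ on matrices.

\begin{lemma}\label{mixing}
Let $|z|\le1/K$. For the operator norm on matrices, $\|\cM_{\alpha\beta}^k\|\le K$ for $k\le n$, and $\|(1-\cM_{-+})^{-1}\|\le K$. If $\|Y\|\le1$, there is a scalar $|c_Y|\le K$ such that $\cM_{\alpha\beta}^{N^2}(Y-c_Yw^2)\approx0$ for all $\alpha,\beta$.
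\end{lemma}

\begin{proof}
We have $\cM_{\alpha\beta}^k(Y)=S_\alpha^*YS_\beta$, where $S_\pm$ is a product of $k$ copies of $\bT_\pm$ of distinct colours applied to the vacuum. This gives the first bound. By \eqref{rankone} and \eqref{ward}, the square of $\cM_{-+}$ has norm at most $1/2$ on Hilbert--Schmidt matrices, and so has that of $\cM_{+-}$. This settles the case $\alpha\ne\beta$.

By \eqref{far}, $\|\cM_{\alpha\alpha}Y\|_2\le K\sqrt L$. Choose $c_Y$ so that $\cM_{++}(Y-c_Yw^2)$ is orthogonal to $|U|^2u$. The matrix $U^*YU-UYU^*$ is orthogonal to $u$, and it has Hilbert--Schmidt norm $O(\sqrt L)$ because $|U-U^*|\le Cw^2$. So \eqref{rankone} gives $\|\cM_{\alpha\alpha}^2(Y-c_Yw^2)\|_2\le\delta^c\sqrt L$ for both signs. Finally, $\|\cM_{\alpha\alpha}^kY'\|\le K\|Y'\|_2/\sqrt L$ for $N\le k\le n$. To see this, expand by \eqref{rankone} up to the first rank-one term, and use the first bound for the remaining factors.
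\end{proof}

\subsection{Propagation of Freeness}

\begin{proposition}\label{propdelta}
W.o.p., $\delta'\le K\theta^{1/7}\delta$, and $\Sigma'(z/\theta)=\Sigma(\omega(z))+O(K\delta)$ for $z\in\theta\Omega$.
\end{proposition}

\begin{proof}
\emph{Step 1: deterministic matrices.} We claim that for $\|Y\|\le1$, w.o.p.,
\begin{equation}\label{eth}
\|Z^*(Y-c_Yw^2)Z\|\le K\theta^{1/6}.
\end{equation}
Take $z=i\theta$ and $\Lambda=\delta^{-1/2}$, and let $\dagger$ denote the adjoint for $\|\cdot\|_\Lambda$. By \eqref{ward}, $\|(\bT_\alpha^\dagger\bT_\beta-c_{\alpha\beta})\xi\|_\Lambda\le\delta^{1/5}\|\xi\|$. Hence
\[
\mathcal P=c_{++}^{-n}\big(\bT_+^n\bT_+^{\dagger n}+\bT_-^n\bT_-^{\dagger n}\big)
\]
satisfies $\|\mathcal P\|\le K$ and $(1-\mathcal P)\bT_\pm^n\approx0$. By \eqref{resolvent2}, $\|(1-\mathcal P)\bG(1-\mathcal P)^*\|\le K$, so that $\|(1-\mathcal P)Z_0\|\le K\sqrt\theta$. Put $Y^\circ=Y-c_Yw^2$. Lemmas \ref{long} and \ref{mixing} give
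\[
\bT_\alpha^{*N^2}Y^\circ\bT_\beta^{2N^2}\approx\cM_{\alpha\beta}^{N^2}(Y^\circ)\bT_\beta^{N^2}\approx0.
\]
Thus $\mathcal P^*Y^\circ\mathcal P\approx0$ and $\|Z_0^*Y^\circ Z_0\|\le K\sqrt\theta$. Lemma \ref{transfer} and \eqref{split} give \eqref{eth}.

\emph{Step 2: a better factorization.} For $|z|\le1/K$, consider
\[
\bGa^{-1}=U^{-1}+s\Sigma(\omega)w^2-s\bP(\bGa).
\]
At $\bGa=U$ the residual is $O(\delta)$, and the linearization in $\bGa^{-1}$ is $1-\cM_{-+}$. By Lemma \ref{mixing} there is an analytic solution $\bGa(z)=U+O(K\delta)$. Define $\tilde\bT_\pm$ with $\bGa$ in place of $U$. Lemma \ref{basic}(3) holds for these operators, and
\[
\bG^{-1}=(1-\tilde\bT_-^*)\bGa^{-1}(1-\tilde\bT_+)-\mathcal N,\qquad\mathcal N=s(\bl^*\bGa\bl-\bP(\bGa)),\qquad\|\mathcal N\|\le Km\delta.
\]
Let $\mathcal R(z)$ be either of the random matrices $\bb^*\bG\bb-\bP(\bGa)$ and $\bb_2^*\bG\bb_1$, restricted as in Section \ref{fock}. For a long product $S$, Lemma \ref{long} shows that $\bG^{-1}$ maps $\sum_j\tilde\bT_+^j\bGa\bb S$ to $\bb S$, up to $\theta^{-C}\delta^{10}$. A second use of that lemma gives
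\begin{equation}\label{Riso}
\|\mathcal R(z)S\|\le\delta^9\qquad(z\in\theta\Omega).
\end{equation}

\emph{Step 3: smoothness in $z$.} Let $O_1,O_2$ be multiplication operators of norm at most $\theta^{-C}$, with $\|O_iS\|\le\delta^5$ for long products $S$. With $\tilde\bG=\sum\tilde\bT_+^j\bGa\tilde\bT_-^{*k}$,
\[
O_1\bG O_2^*=O_1(\tilde\bG+\tilde\bG\mathcal N\tilde\bG)O_2^*+O(\theta^{-C}\delta^2).
\]
By Lemma \ref{long} for $\mathcal N$ and $\mathcal N^*$, all the series may be truncated at $n$. The truncated expression is analytic on $|z|\le1/K$ and bounded by $\theta^{-C}$. Let $h=\theta^\beta$, with $\beta$ a small constant, and take a fixed $j$ with $(Kh)^j\le\delta^2$. Cauchy's estimate and Lemma \ref{transfer} give, for $z\in\theta\Omega$ and w.o.p.,
\begin{equation}\label{difference}
\Big\|\sum_{k=0}^j(-1)^k\binom jkO_1\bG(z+ikh)O_2^*\Big\|\le\theta^{-C}\delta^2.
\end{equation}
Here $C$ does not depend on $j$.

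\emph{Step 4: conclusion.} When $y\ge h$ we may take $m=N^{30}/h$. Since $\|\bb^*\bT_\pm\|\le\sqrt m\,\delta$, \eqref{resolvent2} gives $\|\mathcal R\|\le Kh^{-C}\delta$ w.o.p.\ at these heights. Apply \eqref{difference} with annihilators for $O_1,O_2$, and recall that $\bGa$ is analytic. For small $\beta$, we get $\|\mathcal R(z)\|\le K\theta^{-1/100}\delta$ for $z\in\theta\Omega$.

By \eqref{Riso}, we may apply \eqref{difference} again, at the point $i\theta$ and with $O_1=O_2=\mathcal R(z)/\delta$. As $\|\bG(iy)\|\le K/h$ for $y\ge h$, we obtain $\|\mathcal R(z)Z_0\|\le K\theta^{1/2-1/50}\delta$. By \eqref{split}, $\|Z^*\mathcal R(z)Z\|\le K\theta^{1/7}\delta$. Finally, \eqref{eth} applies to $\bP(\bGa)-\Sigma(\omega)w^2$, whose norm is at most $K\delta$. This proves the bound on $\delta'$, with some scalar $\Sigma(\omega)+O(K\delta)$ in place of $\Sigma'$. Since $\Tr w'^2\le K\Tr w'^4$, the two scalars differ by at most $K\theta^{1/7}\delta$.
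\end{proof}

\subsection{Propagation of the Covariance}
Consider at most four tensor factors, each carrying $H'$ or its complex conjugate, with the same variables $g_a$. Let $\bG_i$ be a weighted resolvent or its adjoint on factor $i$, and write $\bG_i^{-1}\approx(1-\bT_i^\sharp)U_i^{-1}(1-\bT_i)$ for its factorization. The commutator $\bP_{ij}=[\bl_j^*,\bl_i]$ is $\bP$ on factors of opposite type, and $\bC$ or its conjugate on factors of the same type. Put $F_{ij}=sU_iU_j\bP_{ij}$.

\begin{lemma}\label{legs}
We have
\[
\prod_i\bG_i\approx\prod_i(1-\bT_i)^{-1}\,\mathcal B\,\prod_i(1-\bT_i^\sharp)^{-1},\qquad\mathcal B^{-1}=\prod_iU_i^{-1}\,\prod_j\Big(1-\sum_{i<j}F_{ij}\Big),
\]
and $\|\mathcal B\|\le\theta^{-C}$. Moreover $\|F_{ij}F_{ik}\|\le K\delta$ for $j\ne k$.
\end{lemma}

\begin{proof}
Write $\bP_{ij}$ as the creation of a particle on one factor followed by its annihilation on the other. The bound on $\Xi$ shows that $\bP_{ij}\bT_i$ and $\bT_j^\sharp\bP_{ij}$ are $O(K\sqrt m\,\delta)$, and it gives the last claim. Also $[\bT_i,\bT_j^\sharp]=-sU_i\bP_{ij}U_j$. Multiply the factorizations one at a time, moving each new $1-\bT_j^\sharp$ to the left. The middle term is multiplied on the right by $U_j^{-1}-\sum_{i<j}sU_i\bP_{ij}$, up to $\theta^{-C}\delta$. All outer factors and all $\bG_i^{-1}$ have inverses bounded by $\theta^{-C}$, so the resulting identity can be inverted.
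\end{proof}

By \eqref{far} and the definition of $\Sigma$,
\begin{equation}\label{denominator}
s\lambda\langle u,U(\omega_1)U(\omega_2)u\rangle\approx s\,\frac{\Sigma(\omega_1)-\Sigma(\omega_2)}{\omega_1-\omega_2}.
\end{equation}
This is $o(1)$ if both points lie in the upper half-plane, and equals $1-y/\Im\omega$ if they are $\omega$ and $\bar\omega$.

\begin{proposition}\label{propeps}
In the setting of Section \ref{step}, assume that $\|\bb^*\bT_\pm^n\|\le\sqrt\delta\,\eps$ for $z\in i[\theta,1]$, and that the new window is regular. Then $\eps'\le K\theta^{1/6}\eps+\theta^{-C}\sigma$ w.o.p.
\end{proposition}

The first assumption holds in the standard regime, by Lemma \ref{long}. It also holds when $\eps=\eps_0$, because $\|\bb^*\bT_\pm\|\le\sqrt m\,\delta$.

\begin{proof}
Let $\Pi=\mathbf 1_{|\bP|>\theta^2\eps}$ and $Y=\theta^{-1/2}\Pi(Z\otimes\bar Z)$, so that $\bP'=Y^*\bP Y+O(K\theta\eps)$. We have $\Pi\bT_\pm^n\approx0$ on both factors. By \eqref{resolvent2} and \eqref{Z}, $\|\Pi(Z\otimes1)\|+\|\Pi(1\otimes\bar Z)\|\le K\sqrt\theta$. In particular $\|Y\|\le K$.

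Apply Lemma \ref{legs} at $z=i\theta$. The outer factors become $O(K)$ after multiplication by $\Pi$. For the map $X\mapsto\bG X\bG$, the operator $\mathcal B$ is bounded, by \eqref{rankone} and \eqref{denominator}. For the map $\mathcal G:X\mapsto\bG X\bG^*$, consider
\[
\mathcal B-\mathcal B|u\rangle\langle u|\mathcal B/\langle u,\mathcal Bu\rangle.
\]
This expression does not change if a multiple of $|u\rangle\langle u|$ is added to $\mathcal B^{-1}$. By \eqref{rankone} it is bounded, and so is $1/\langle u,\mathcal Bu\rangle$. By Lemma \ref{basic}(1), the outer factors act trivially on $u$. Hence, w.o.p.,
\[
\big\|\Pi\big(\mathcal G-\mathcal G|u\rangle\langle u|\mathcal G/\langle u,\mathcal Bu\rangle\big)\Pi\big\|\le K.
\]
Both $\mathcal Gu$ and $\mathcal G^*u$ are multiples of $\Im\bG$. Thus $s_2(\Pi(\Im\bG\otimes\overline{\Im\bG})\Pi)\le K$, and \eqref{split} gives $s_2(Y)\le K\theta^{1/6}$.

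This suffices if $\eps\ge1/K$. Otherwise, let $u_1$ be the top singular vector of $\bP$. Since $\|\bP'\|\ge c$ by regularity, $\|Y^*u_1\|\ge1/K$. As $Y$ is within $K\theta^{1/6}$ of rank one, it has norm at most $K\theta^{1/6}$ on $(Y^*u_1)^\perp$. It maps this hyperplane into $u_1^\perp$, where $\|\bP\|\le\eps$. So $s_2(\bP')\le K\theta^{1/6}\eps$.

For $\bC$, use $\Pi=\mathbf 1_{|\bC|>\theta^2\eps}$ and $Z\otimes Z$. Now every $\mathcal B$ is bounded, so $\|Y\|\le K\theta^{1/6}$.
\end{proof}

\begin{proposition}\label{propdefect}
W.o.p., $\mathfrak d'\le K\theta\mathfrak d+K\sqrt\theta\min(\mathfrak d,1)$.
\end{proposition}

\begin{proof}
Regard tensors as vectors on four factors: the row and column indices $1,2$ of the first matrix, and $3,4$ of the second. Let $u_0=|U(\omega(0))|^2u$, and let $p_1$ be the projection onto $u_0^\perp$ along $u$. Put $\Psi=(p_1\otimes p_1)(\bC-v\bF)$. Its contraction with $u_0$ on the pair $12$, or on the pair $34$, vanishes. We choose $v$ so that its double contraction on the pairs $14$ and $23$ vanishes too. For $(p_1\otimes p_1)\bF$, this double contraction and the norm are both of order $L$. So $\bC\mapsto\Psi$ is a bounded linear map which annihilates $\mathcal V$, and $\|\Psi\|_2\le C\mathfrak d$. A single contraction of $\Psi$ with $u_0$ on $14$ or $23$ has norm at most $K\min(\mathfrak d,1)$, since $\bP$ is bounded and $|v|\le K/L$.

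Conjugation by $Z\otimes Z$ maps $\mathcal V$ into $\mathcal V'$. By \eqref{Z},
\[
\mathfrak d'^2\le K\theta^2\max\Big|\Big\langle\Psi,\prod_i\bG_i\,\Psi\Big\rangle\Big|,
\]
where the product is over a subset of the factors, with heights $y_i\in[\theta,1]$. By Lemmas \ref{legs} and \ref{basic}(1), we may replace the product by $\mathcal B$, with error $\delta^c\|\Psi\|_2^2$. Products of overlapping $F_{ij}$ are small. So $\mathcal B$ is, with the same error, a sum over partial matchings of tensor products. An unmatched factor carries $U_i$, and a pair carries $F_{ij}(1-F_{ij})^{-1}U_iU_j$.

By \eqref{rankone} and \eqref{denominator}, a pair operator is bounded unless the factors have opposite types and the spectral parameters lie in opposite half-planes. In that case it has rank one, up to a small error. Its denominator is at least $c(y_i+y_j)$, by Cauchy--Schwarz and \eqref{denominator}, and its left and right vectors are $u_0+O(y_i+y_j)$. It therefore equals $O(1)+O(\theta^{-1})|u_0\rangle\langle u_0|$. By the choice of $\Psi$, we get $|\langle\Psi,\mathcal B\Psi\rangle|\le K\mathfrak d^2+K\theta^{-1}\min(\mathfrak d,1)^2$.
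\end{proof}

\subsection{The Local Law}
We return to the original units. Let $H_t=W+\sum_aB_a(t)A_a$, with independent Brownian motions $B_a$, and put
\[
x(\eta)=\max\big(\eta,\ M^{-1/10},\ 1/(D\eta)\big).
\]

\begin{theorem}\label{induction}
The following holds w.o.p. Let $\eta\in[N^A/D,N^{-A}]$ be a power of $2$, let $1-t\le\eta$ be zero or a power of $2$ at least $1/D$, and let $E$ lie in a fixed neighbourhood of $I$. Then the window $(H_t,E,\eta)$ is regular, has parameters $x(\eta)^{\mathsf b}$ and $x(\eta)^{\mathsf a}$, and satisfies \eqref{far}. Moreover
\begin{equation}\label{defectbound}
\mathfrak d\le M^{-1/3}L+K,\qquad\text{and}\qquad\mathfrak d\le K(LM^{-1/4})^{1/3}\ \text{ if }L\le M^{1/4}.
\end{equation}
\end{theorem}

Together with Proposition \ref{firstfree}, the case $t=1$ proves Theorem \ref{local}, after increasing $A$.

\begin{proof}
We use induction on decreasing $\eta$. All quantities are $D^C$-Lipschitz in the spectral parameters, so nets make the estimates uniform.

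\emph{Larger windows give \eqref{far}.} In the units of the window, $w^2\le C\sum_y\Im G(iy)$, with $O(N)$ dyadic values $y\ge1$. The centring vectors of the windows at scales $y$ and $y/2$ differ by at most $C\sigma(y)\sqrt y$. The bound on $\Phi(G)$ at scale $y$, or Proposition \ref{firstfree} for the largest scales, therefore gives
\[
\Phi(\Im G(iy))\le K+K\min(\delta,1/y)|H|.
\]
Summing over $y$ gives the first part of \eqref{far}. For the second, use $\Tr\Im G(iy)\le CL$. Also take the trace of the last display against $\Im G(iy')$ with $y'\le y$, and use the symmetry in $y,y'$.

\emph{Covering the energies.} A step from $(H_{1-\eta},E,\eta)$ produces the window of $H_t$ at scale $\theta\eta$, where $t=1-\eta+s\eta$. Its centre is
\[
E'=E+\langle H_t-H_{1-\eta}\rangle-s\eta\Re\Sigma_q(E).
\]
This is continuous in $E$ and within $K\sqrt\eta$ of it. By the intermediate value theorem, the new centres cover the old interval shortened by $K\sqrt\eta$. The total loss is $o(1)$.

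\emph{The first scales.} Let $\eta\ge N^{-2A}$. Proposition \ref{firstfree} gives regularity and $\delta\le K\eta^{1/4}$; the centring is negligible by Bessel's inequality. Trivially $\mathfrak d\le M^{-1/2+o(1)}L$. Proposition \ref{firstgap} gives $\eps\le\eps_0$ at the scale $\eta/\theta$, where $\theta\asymp\eta^{c}$ and $c$ is small in terms of $C_0$. One use of Proposition \ref{propeps} then gives $\eps\le\eta^{\mathsf a}$ at scale $\eta$.

\emph{The inductive step.} To reach a scale $\eta'<N^{-2A}$, take a power of two $\theta\asymp x(\eta')^{\mathsf g}$ and start from $\eta=\eta'/\theta$. By \eqref{sigma} and \eqref{defectbound}, we are in the standard regime. Since $x(\eta')\ge\theta x(\eta)$, Propositions \ref{propdelta} and \ref{propeps} reproduce the parameters. By Proposition \ref{propdelta} and Lemma \ref{basic}(4), the error in regularity grows by at most $N^{-2}$ in each of at most $N$ steps.

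In fact any scale is reached in $J=O(\log N+N/\log M)$ steps, so $K^J=M^{o(1)}$ by Lemma \ref{strings}(1). Iterating $\mathfrak d'\le K\theta\mathfrak d+K$ gives the first bound in \eqref{defectbound}. A sequence of steps ending below $L=M^{1/4}$ passes through $[M^{1/4},M^{1/3}]$, where $\mathfrak d\le K$. From there on $\mathfrak d'\le\theta^{1/3}\mathfrak d$, which gives the second bound.
\end{proof}

\section{The Microscopic Scale}\label{micro}

\subsection{Comparison with Gaussian Unitary Noise}
Choose powers of two $L\asymp M^{1/1600}$ and $L_0\asymp L^{\mathsf b'}$, with $\mathsf b'\ll\mathsf b$. Put $t=1-L_0/D$. Condition on $H_t$, assuming the conclusions of Theorem \ref{induction}. We also assume those of Theorem \ref{local} for $H_t/\sqrt t$, which has the form \eqref{model}. We work in the window at $E$ of width $L/D$, where $\delta=L^{-\mathsf b}$ and $\mathfrak d\le L^{-100}$. We write $X\lesssim Y$ for $X\le L_0^CY$; note that $K\lesssim1$.

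The remaining centred noise is $\sqrt sX$, with $s=L_0/L$ and $X=\sum g_aA_a$. In \eqref{gue} we have $v\asymp1/L$. Let $\chi=\mathbf 1_{|H|\le1}$, let $X_0$ be a GUE matrix on the range of $\chi$ with entries of variance $v$, and put
\[
\mathfrak c=\Re\big(\Sigma(i)-v\Tr G(i)\big)+v\Tr\big((1-\chi)H^{-1}\big).
\]
By \eqref{far}, $|\mathfrak c|\le K$.

\begin{proposition}\label{sine}
The eigenvalues of $L\rho_q(E)(H+\sqrt sX+s\mathfrak c)$ converge in law to $\mathcal X$, uniformly in $E$ and in the conditioning.
\end{proposition}

\begin{proof}
First consider $H+\sqrt sX_0$. The range of $\chi$ has dimension of order $L$, and the local law holds down to $y_0=\sqrt{L_0}/L$. So Theorem \ref{dbm} applies to this block. By subordination, the density of the free convolution is determined by $\Im\Tr\chi G(\omega)$ at a point with $\Im\omega\asymp s$ and $|\omega|\le Ks$. It is $L\rho_q(E)(1+o(1))$ eigenvalues per unit length. Thus the rescaled spectrum converges to $\mathcal X$. The same theorem, with the local law at larger distances, shows that $L^{-1}\Im\Tr(H+\sqrt sX_0-i/L)^{-1}$ is tight. Poisson integrals determine measures, so it remains to compare their joint laws for the two matrices.

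For $0\le\tau\le1$, put $V=\sqrt{s\tau}\,X+\sqrt{s(1-\tau)}\,X_0+\tau s\mathfrak c$. Let $G=(H+V-\zeta/L)^{-1}$, with $\zeta$ fixed and not real. In the smaller window of width $s$, the matrix $V$ satisfies the assumptions of Lemma \ref{compare} w.o.p., by \eqref{far} and the Khintchine inequality. The change of centring is a scalar $O(Ks)$, by \eqref{gue}. Therefore $|\Tr\Im G|\lesssim L$, that is, $\|G\|_2\lesssim L$.

Put $\bG=w^{-1}Gw^{-1}$ and $U_0=(1-\chi)w^{-2}(H-\zeta/L)^{-1}$. We have $\|wVw\|\lesssim L^{-1/2}$ and $\|wVw\|_2\lesssim1$. The identity $(1-\chi)\bG=U_0-U_0\,wVw\,\bG$ and its counterpart on the right give
\begin{equation}\label{apriori}
\|w^{-1}G\|_2+\|\bG-U_0\|_2\lesssim L,\quad\|(1-\chi)G\|_2\lesssim\sqrt L,\quad\|(1-\chi)(\bG-U_0)(1-\chi)\|_2\lesssim1.
\end{equation}
In particular $w^{-1}(G-(H-i)^{-1})w^{-1}$ has Hilbert--Schmidt norm $\lesssim L$. Use \eqref{gue} on this difference, and the parameter $\delta$ on $(H-i)^{-1}$. The projections $p_0$ contribute $O(\|G\|/L^2)$, and $\Im(\Sigma(i)-v\Tr(H-i)^{-1})=O(1/L)$. With \eqref{apriori}, we obtain
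\[
\Phi(G)-v\Tr(\chi G)\chi-\mathfrak c=v\Tr(\chi G)(1-\chi)+\mathcal E,\qquad\|w\mathcal Ew\|\lesssim\delta+L^{-1/2}.
\]
Since $|\Tr\chi G|\lesssim L^{3/2}$, it follows that
\[
\frac sL\Big|\Tr G^2\big(\Phi(G)-v\Tr(\chi G)\chi-\mathfrak c\big)\Big|\lesssim\delta+L^{-1/2}.
\]
For two such resolvents, \eqref{gue} and \eqref{apriori} likewise give
\[
\frac s{L^2}\Big|\sum_a\Tr(A_aG_1^2)\Tr(A_aG_2^2)-v\Tr(\chi G_1^2\chi G_2^2)\Big|\lesssim L^{-1/2}.
\]
Let $f$ have bounded first and second derivatives. By Gaussian integration by parts, the $\tau$-derivative of $\E f(L^{-1}\Im\Tr G_1,\dots,L^{-1}\Im\Tr G_k)$ is a sum of terms of these two kinds. It is $o(1)$ because $\mathsf b'\ll\mathsf b$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
In the original units, Proposition \ref{sine} gives convergence to $\mathcal X$ for the spectrum of $H_1$ seen from
\[
\hat E=E+\langle H_1-H_t\rangle-\mathfrak cL_0/D=E+o(1).
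\]
Move $E$ by $1/D$, which is $1/L$ in the units of the window. In these units the centring vector changes by $O(\sigma/L)$. The number $\mathfrak c$ changes by at most $K\delta$, since at most $K$ eigenvalues cross the boundary of $\chi$. Thus, w.o.p., $\hat E$ moves by $(1+o(1))/D$. As $E$ runs over $I\cap D^{-1}\mathbb Z$, the intervals $[\hat E,\hat E+1/D]$ therefore tile $I$ up to a set of measure $o(1)$. Since $\mathcal X$ is translation invariant, $\mathcal X_E$ converges in law to $\mathcal X$ when $E$ is uniform in $I$ and independent of $H$.

Let $F_r$ be the average of the translates of $F$ over $[0,r]$. For fixed $r$, the averages of $F(\mathcal X_E)$ and $F_r(\mathcal X_E)$ over $I$ differ by $o(1)$ in mean. Hence
\[
\limsup_N\E\Big|\frac1{|I|}\int_IF(\mathcal X_E)\,dE-\E F(\mathcal X)\Big|\le\E|F_r(\mathcal X)-\E F(\mathcal X)|.
\]
The right side tends to zero as $r\to\infty$, because the sine process is ergodic \cite{Soshnikov}.

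For the gaps, apply this to truncations of $F(\sum_i\delta_{x_i})=\sum_ih(x_i)f(x_{i+1}-x_i)$, where $f$ and $h\ge0$ are continuous with compact support. By the global law, the mean of $\mathcal X_E(h)$ converges to $\E\mathcal X(h)$. So $\mathcal X_E(h)$ is uniformly integrable, and the truncation can be removed. \qed

\end{document}
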